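\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\M{\mathcal M}
\def\Me{\mathcal M^{\mathsf e}}
\def\K{\mathcal K}
\def\U{\mathcal U}
\def\V{\mathcal V}
\def\W{\mathcal W}
\def\eps{\varepsilon}
\def\ord{\mathsf{ord}}
\def\supp{\mathsf{supp}}
\def\ocap{\mathsf{cap}}
\def\cost{\mathsf{cost}}
\def\Leb{\mathsf{Leb}}
\def\Irr{\mathsf{Irr}}
\def\mdm{\mathsf{mdim}_{\mathsf M}}
\def\dimr{\dim_{\mathsf{rat}}}

\begin{document}

\title[Odometers and zero-dimensional models]{Odometers and zero-dimensional models of systems without markers}
\author{Claude}
\date{Autonomous unpublished manuscript}

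\begin{abstract}
By a theorem of Lindenstrauss, a system of finite entropy with an infinite minimal factor has the small boundary property, and hence an isomorphic zero-dimensional extension. An example of Dranishnikov and Levin shows that aperiodicity cannot replace the minimal factor. We prove that every failure is due to odometers or periodic orbits: a system of finite entropy has the small boundary property if and only if its subsystems carrying only such measures have it. For an arbitrary system, we show that the dynamical dimension is the larger of the least metric mean dimension and a term coming from these measures. In particular, a system with at most countably many of them, and with metric mean dimension below $n/2$, embeds in the shift on $([0,1]^n)^\Z$. No marker property is assumed.
\end{abstract}

\maketitle

\section{Introduction}

The Jewett--Krieger Theorem represents an ergodic automorphism by a strictly ergodic homeomorphism of a zero-dimensional space. Hansel extended it to non-ergodic automorphisms, and Downarowicz and Weiss \cite{DW} showed that the model can be kept free of unwanted ergodic measures. In these theorems one may discard a null set of ergodic components. The problem becomes harder when one starts from a topological system and asks for a zero-dimensional model of \emph{all} its invariant measures. The standard route leads through the \emph{small boundary property}, that is, the existence of a base of open sets whose boundaries are null for every invariant measure. Lindenstrauss \cite{L} established this property for systems of finite entropy which have an infinite minimal factor. The survey \cite{DK} records as unknown how far the latter assumption can be weakened.

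Gutman \cite{G} replaced the minimal factor by the \emph{marker property}: for each $n$ some open set meets every orbit and is disjoint from its first $n$ images. This is also the hypothesis of the sharp theorem on embedding in cubical shifts \cite{GQT}. However, aperiodic systems need not have markers \cite{TTY}. Moreover, Dranishnikov and Levin \cite{DL} found an aperiodic isometry which embeds in no cubical shift, refuting a conjecture of Lindenstrauss and Tsukamoto \cite{LT}. Meyerovitch \cite{M} then introduced a \emph{dynamical dimension}, which vanishes exactly for systems with the small boundary property, and Shi \cite{S} proved that it governs embeddability. It equals the mean dimension in the presence of markers. Without them it can be infinite even when the entropy is zero.

The aim of this paper is to find where the extra dimension comes from. All ergodic measures of the Dranishnikov--Levin system are odometers, and we show that this is no accident. The dynamical dimension can exceed the metric mean dimension only on account of ergodic measures isomorphic to odometers or periodic orbits. Thus a condition on the isomorphism types of the ergodic measures takes over the role of markers, both in the construction of zero-dimensional models and in the embedding theorem.

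The method is spectral. After removing the orbits which visit a rarely visited open set, we are left with a uniform system, in the sense of \cite{DW}, whose irrational spectrum is Diophantine. If this spectrum is concentrated, a filter produces a signal with few degrees of freedom, and its peaks serve as markers. If it is spread out, a random filter puts covers in general position, and no markers are needed. That the remainder can be made a family of strictly ergodic systems appears in \cite{OT}; we prove the spectral version that we need. We also borrow the use of random perturbations against covering numbers from \cite{LW}, band-limited signals from \cite{GT}, and Voronoi tilings of orbits from \cite{GLT}. Perturbations by convolutions are used in \cite{S}, and the Kolmogorov--Ostrand device of disjoint grids in \cite{M}.

Section~\ref{sec2} contains the exact statements and the tools. The proofs occupy Section~\ref{sec3}.

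\section{Rational measures and dimension; terminology and useful facts}\label{sec2}

\subsection{The dimension of a system}

A \emph{system} $(X,T)$ is a compact metrizable space with a homeomorphism, and a \emph{subsystem} is a closed invariant subset. We write $\M(X)$ and $\Me(X)$ for the sets of invariant and of ergodic measures. Let $\T=\R/\Z$ and $e(\lambda)=e^{2\pi i\lambda}$, and let $\|\lambda\|$ be the distance from $\lambda$ to $\Z$. The spectral measure $\sigma_{f,\mu}$ of a real continuous function $f$ is given by
$$
\int e(n\lambda)\,d\sigma_{f,\mu}=\int f\cdot f\circ T^n\,d\mu .
$$
It is symmetric and depends continuously on $\mu$. The letter $C$ denotes absolute constants, unless stated otherwise.

\begin{defn}
An ergodic measure $\mu$ is \emph{rational} if all the measures $\sigma_{f,\mu}$ are concentrated on the rationals. Equivalently, $\mu$ is isomorphic to a periodic orbit or to an odometer. A subsystem is \emph{rational} if all its ergodic measures are rational.
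\end{defn}

A \emph{shrinking} of a finite open cover $\U=(U_1,\dots,U_m)$ is an open cover $\V=(V_1,\dots,V_m)$ with $\overline{V_i}\subset U_i$. We put
$$
\ord(\V,x)=|\{i:x\in\overline{V_i}\}|-1 .
$$
This function is upper semicontinuous in $x$, and further shrinking does not increase it.

\begin{defn}
For $\K\subset\M(X)$ let
$$
\mathsf D(\K)=\sup_\U\,\inf_\V\,\sup_{\mu\in\K}\int\ord(\V,x)\,d\mu ,
$$
where $\V$ ranges over the shrinkings of $\U$, and $\mathsf D(\emptyset)=0$. The \emph{dynamical dimension} is $\dim(X,T)=\mathsf D(\M(X))$. The \emph{rational dimension} $\dimr(X,T)$ is the infimum of $\sup_j\mathsf D(\K_j)$ over all countable covers $(\K_j)$ of the set of rational measures.
\end{defn}

Grouping and shrinking the members of a refinement shows that $\dim(X,T)$ agrees with the invariant of \cite{M}. For a subsystem $Y$, extending covers from $Y$ to $X$ gives $\mathsf D(\M(Y))=\dim(Y,T)$. A single measure has $\mathsf D(\{\mu\})=0$.

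Given a compatible metric $d$, let $h(\tau)$ be the exponential growth rate, in $L$, of the least number of sets of diameter at most $\tau$ in the metric $\max_{0\le j<L}d(T^jx,T^jy)$ needed to cover $X$. The (lower) \emph{metric mean dimension} \cite{LW} is
$$
\mdm(X,d)=\liminf_{\tau\to0}\frac{h(\tau)}{\log(1/\tau)} .
$$
It vanishes whenever the topological entropy is finite. Our main results are the following.

\begin{thm}\label{main}
For every system,
$$
\dim(X,T)=\max\Bigl\{\inf_d\mdm(X,d),\ \dimr(X,T)\Bigr\}.
$$
\end{thm}

\begin{thm}\label{main2}
Suppose that $(X,T)$ has finite entropy or, more generally, that $\mdm(X,d)=0$ for some $d$. Then $\dim(X,T)$ is the supremum of the dimensions of the rational subsystems (zero if there are none). In particular, $X$ has the small boundary property if and only if all its rational subsystems have it.
\end{thm}

The last sentence uses the first of three known facts.
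\begin{enumerate}
\item[(A)] $\dim(X,T)=0$ if and only if $X$ has the small boundary property \cite[Theorem 5.1]{M}.
\item[(B)] If $\dim(X,T)<n/2$, then $X$ embeds equivariantly in the shift on $([0,1]^n)^\Z$ \cite[Theorem 1.1]{S}.
\item[(C)] The small boundary property yields a zero-dimensional extension which is \emph{isomorphic}: every invariant measure has a unique lift, and the factor map is an isomorphism for this lift \cite{DK}. Every aperiodic zero-dimensional system has a \emph{minimal Cantor model}, that is, a minimal Cantor system with an affinely homeomorphic simplex of invariant measures, in which corresponding measures are isomorphic \cite{D}.
\end{enumerate}
Together with Theorem~\ref{main} they give:

\begin{cor}\label{cor}
Suppose that $(X,T)$ has at most countably many rational measures. Then $\dim(X,T)=\inf_d\mdm(X,d)$, and:
\begin{enumerate}
\item if $\mdm(X,d)<n/2$ for some $d$, then $X$ embeds in $([0,1]^n)^\Z$;
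\item if the entropy is finite, then $X$ has the small boundary property, has an isomorphic zero-dimensional extension, and embeds in $[0,1]^\Z$; if $X$ is also aperiodic, it has a minimal Cantor model.
\end{enumerate}
\end{cor}

The constant $1/2$ is optimal already for minimal systems \cite{LT}. Here are three examples.

\begin{exam}
If the entropy is finite and every ergodic measure is nonatomic and weakly mixing, then all conclusions of Corollary~\ref{cor}(2) hold, whatever the topological factors of $X$ may be.
\end{exam}

\begin{exam}\label{exDL}
The system of \cite{DL} is an infinite product of spheres, on which $T$ acts by rotations of orders $p,p^2,p^3,\dots$. It is aperiodic, its entropy is zero, and each of its ergodic measures is the $p$-adic odometer. Its dimension is infinite \cite[Corollary 10.2]{M}. So odometers cannot be omitted from our statements.
\end{exam}

\begin{exam}\label{exW}
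Absence of rational measures does not by itself produce markers. Let $F\subset\T$ be a closed set of irrationals with $\Leb(F)>1/2$. Let $W$ be the shift on the sequences with values in the unit sphere of $\mathbb C^2$ whose spectrum (the support of the distributional Fourier transform) lies in $F$. This system has no rational measures. We claim that every continuous $f:W\to\R$ is constant on some orbit, which excludes markers. As in \cite{TTY}, the argument uses prime periods.

Extend $f$ to $(\mathbb C^2)^\Z$ and let $q$ be a large prime. The $q$-periodic sequences with frequencies within $1/q$ of $F$ form a space of real dimension larger than $2q$, and the shift acts freely on the sphere $\sum_{n<q}|x_n|^2=q$. Send $x$ to the pair of sequences $(|x_n|^2)$ and $(f(T^nx))$, taken modulo constants. This is an equivariant map to a space of dimension $2q-2$, so it has a zero, by the Borsuk--Ulam theorem for $\Z/q\Z$ \cite{Do}. A limit point of such zeros, as $q\to\infty$, proves the claim.

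Since $W$ has metric mean dimension at most $3$, Corollary~\ref{cor} shows that the product of $W$ with the system of Example~\ref{exDL} embeds in $([0,1]^7)^\Z$.
\end{exam}

\subsection{Negligible sets of measures}

We will use the following standard consequence of compactness.
\begin{enumerate}
\item[(D)] If $\Theta$ is bounded and upper semicontinuous, and $\int\Theta\,d\mu<a$ for all ergodic $\mu$, then $\sum_{n<N}\Theta\circ T^n<aN$ everywhere, for all large $N$.
\end{enumerate}

The \emph{capacity} of a Borel set is $\ocap(U)=\sup_{\mu\in\M(X)}\mu(U)$. By upper semicontinuity, a closed set has open neighborhoods of almost the same capacity. An open set $U$ \emph{detects} $\mu$ if $\mu(U)>0$. The undetected measures form a closed set. The ergodic ones among them are exactly the ergodic measures of the subsystem
$$
X_U=X\setminus\bigcup_{n\in\Z}T^nU .
$$

\begin{defn}
For $\K\subset\Me(X)$, let $\cost(\K)$ be the infimum of the capacities of open sets detecting every member of $\K$. We call $\K$ \emph{negligible} if $\cost(\K)=0$.
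\end{defn}

The cost is countably subadditive.

\begin{lem}\label{transfer}
For a subsystem $Y$, the cost of $\Me(Y)$ is the same in $Y$ and in $X$.
\end{lem}

\begin{proof}
A relatively open $V\subset Y$ detecting all of $\Me(Y)$ meets every orbit in $Y$. By compactness, so does some closed $F\subset V$. An ergodic measure which charges $F$ is carried by $Y$, so $F$ has the same capacity in $X$ as in $Y$. Now take a small neighborhood of $F$ in $X$. The other inequality is obtained by restriction.
\end{proof}

\subsection{Spectral gaps and uniform subsystems}

\begin{lem}\label{band}
Let $f$ be real and continuous, $p\ge1$ and $\theta>0$. The set of ergodic measures with
$$
\sigma_{f,\mu}(\{\lambda:0<\|p\lambda\|<\theta\})>0
$$
has cost at most $C\theta$.
\end{lem}

\begin{proof}
We may assume that $\theta\le1/100$. Let $S=T^p$. The spectral measure $\sigma^S$ of $f$ under $S$ is the image of $\sigma_{f,\mu}$ by $\lambda\mapsto p\lambda$, and it is symmetric. Let $\zeta$ be a small absolute constant. The intervals $J_t=(t-2\zeta t,t+2\zeta t)$ with $t=\theta(1-\zeta)^k$, $k\ge0$, cover $(0,\theta)$, and these numbers $t$ add up to $\theta/\zeta$. So it suffices to detect the measures with $\sigma^S(J_t)>0$ by an open set of capacity at most $10t$.

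Let $\chi=\sum_n\hat\chi(n)e(n\,\cdot)$ be smooth, nonnegative, and positive exactly on $J_t$. The function $u=\sum_n\hat\chi(n)f\circ S^n$ is continuous, and $\int|u|^2d\mu=\int\chi^2d\sigma^S$. We measure arguments in $\T$. Let $U$ be the open set of points $x$ such that $z_n=u(S^nx)$ satisfies $\arg z_0\in(-t,t)$ and
$$
z_nz_{n+1}\ne0,\qquad \arg(z_{n+1}/z_n)\in(\tfrac t2,\tfrac{3t}2)\qquad\text{for }0\le n\le\tfrac1{2t}.
$$
If $x\in U$ and $4\le n\le\frac1{2t}$, then $\arg z_n\in(t,\frac34+t)$, so $S^nx\notin U$. Hence $\ocap(U)\le10t$.

Suppose that $u$ does not vanish identically on the $S$-orbit of $x$. The sequence $a_n=e(-nt)z_n$ has spectrum in $[-2\zeta t,2\zeta t]$. Bernstein's inequality gives
$$
|a_{n+1}-a_n|\le C\zeta t\,\sup_k|a_k| .
$$
Moving along the orbit, we may assume that $|a_0|>0.9\sup_k|a_k|$. If $\zeta$ is small, then for $0\le n\le3/t$ we get $|a_n|\ge\frac12\sup_k|a_k|$ and $\arg(z_{n+1}/z_n)\in(\frac t2,\frac{3t}2)$. Therefore $\arg z_n$ enters $(-t,t)$ at some time $n\le2/t+1$, and then $S^nx\in U$. If $\sigma^S(J_t)>0$, this applies to some $x\in\supp(\mu)$, and so $\mu(U)>0$.
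\end{proof}

We say that $u$ has \emph{gap $\theta$} for $\mu$ if $\sigma_{u,\mu}(\{0<\|\lambda\|<\theta\})=0$. For $\theta\le\frac12$ consider the kernel
$$
\varphi_\theta(n)=\theta\Bigl(\frac{\sin\pi\theta n}{\pi\theta n}\Bigr)^2 ,
$$
whose Fourier transform is $(1-\|\lambda\|/\theta)_+$. It has sum $1$, it is at most $\min\{\theta,1/(\theta n^2)\}$, and it is at least $\theta/3$ for $|n|\le\frac1{2\theta}$. If $\mu$ is ergodic and a continuous $u$ has gap $\theta$ for $\mu$, then
\begin{equation}\label{exact}
\sum_n\varphi_\theta(n)\,u(T^nx)=\int u\,d\mu\qquad\text{for all }x\in\supp(\mu).
\end{equation}
Indeed, this holds almost everywhere by the spectral theorem, and the left side is continuous. If moreover $u\ge0$, then for each $x\in\supp(\mu)$,
\begin{equation}\label{peak}
\max_{|n|\le C/\theta}u(T^nx)\ge\frac12\int u\,d\mu .
\end{equation}
To see this, note that by \eqref{exact} the sum of $u(T^nx)$ over any interval of length $1/\theta$ is at most $C\theta^{-1}\int u\,d\mu$. Hence the terms of \eqref{exact} with $|n|>K/\theta$ contribute at most $CK^{-1}\int u\,d\mu$.

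\begin{prop}\label{uniform}
Let $(f_k)$ be dense in the unit ball of $C(X,\R)$, and let $\eta>0$. There are numbers $\theta_k>0$ and a subsystem $Z$, with set of ergodic measures $E$, such that:
\begin{enumerate}
\item $\cost(\Me(X)\setminus E)<\eta$;
\item for $\mu\in E$, the measure $\sigma_{f_k,\mu}$ is concentrated on the union of the rationals and the closed set
$$
\Gamma_k=\{\lambda:\|p\lambda\|\ge\theta_kp^{-2}\text{ for all }p\ge1\};
$$
\item there is a continuous invariant map $x\mapsto\mu_x$ from $Z$ onto $E$, with $\mu_x=\mu$ for $x\in\supp(\mu)$.
\end{enumerate}
In particular, $E$ is compact. For closed $\K\subset E$, the set $Z_\K=\{x\in Z:\mu_x\in\K\}$ is a subsystem with $\Me(Z_\K)=\K$.
\end{prop}

\begin{proof}
Choose $\theta_k$ with a small sum, and apply Lemma~\ref{band} to all triples $(f_k,p,\theta_kp^{-2})$. Let $U$ be the union of the resulting open sets, so that $\ocap(U)<\eta$. Let $Z$ be the closure of the union of the supports of the undetected ergodic measures. Then $Z\cap U=\emptyset$, and (1) and (2) hold.

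By \eqref{exact}, the continuous function $\sum_n\varphi_{\theta_k}(n)f_k\circ T^n$ equals $\int f_k\,d\mu$ on the support of each $\mu\in E$. So the assignment $x\mapsto\mu$, for $x\in\supp(\mu)$, extends to a continuous invariant map $Z\to\M(Z)$. Each nonempty fiber is a subsystem and thus carries an ergodic measure, which must be the value of the map on that fiber.
\end{proof}

\subsection{Perturbations of covers}

Continuous functions $g_1,\dots,g_m$ with values in $[0,1]$ are \emph{adapted} to a cover $\U$ if $\{g_i>0\}\subset U_i$ and $\max_ig_i\equiv1$. They can be chosen Lipschitz. If $\xi_i$ are continuous, $|\xi_i|\le\frac14$ and $0<\tau<\frac12$, then the sets
\begin{equation}\label{shrink}
V_i=\bigl\{g_i+\xi_i>\max_j(g_j+\xi_j)-\tau\bigr\}
\end{equation}
form a shrinking of $\U$. Its order plus one is at most the number of indices $i$ for which $g_i+\xi_i$ is within $\tau$ of the maximum.

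Let $v:X\to[-1,1]$ be continuous, let $A,L$ be positive integers, and put $R=AL$. For $x\in X$ define a quadratic form on $\R^L$ by
$$
q_x(a)=\frac1R\sum_{n=0}^{R-1}\Bigl(\sum_{j=0}^{L-1}a_j\,v(T^{n+j}x)\Bigr)^2 .
$$
We call $x$ \emph{$(b,\kappa,\eps)$-nondegenerate} if, for every $I\subset\{0,\dots,L-1\}$, there is a subspace of $\R^I$ of dimension at least $b|I|-\eps L$ on which $q_x(a)\ge\kappa|a|^2$. The \emph{record} of $x$ consists of the numbers $g_i(T^jx)$ with $0\le j<L$, and $v(T^jx)$ with $0\le j<L+R$.

\begin{lem}\label{filter}
Given $m$, $A$, $\kappa>0$ and $b,\eps\in(0,1]$, there is $\tau_0>0$ such that the following holds for all $\tau<\tau_0$, all $L$, and all $\U$, $g_i$, $v$ as above. Let $\Omega$ be a set of $(b,\kappa,\eps)$-nondegenerate points, split into $N$ classes, in each of which the records differ by at most $\tau$ in every coordinate. Then $\U$ has a shrinking $\V$ with
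$$
\sum_{j<L}\ord(\V,T^jx)\le\frac1b\Bigl(\frac{\log N}{\log(1/\tau)}+4m^2\eps L\Bigr)\qquad(x\in\Omega).
$$
\end{lem}

\begin{proof}
Put $\omega^2=\eps/(144(A+1))$. Let $w^i_n$, for $1\le i\le m$ and $0\le n<R$, be independent centered Gaussian variables of variance $\omega^2/R$. Let
$$
\tilde\xi_i=\sum_nw^i_n\,v\circ T^n ,
$$
and let $\xi_i$ be the truncation of $\tilde\xi_i$ to $[-\frac14,\frac14]$. We define $\V$ by \eqref{shrink}.

Let $\mathcal E$ be the event that each polynomial $\sum_nw^i_ne(n\lambda)$ is bounded by $3\omega$. By Bernstein's inequality, $\mathcal E$ holds if the real and imaginary parts are bounded by $\omega$ at $7R$ equally spaced points. \v Sid\'ak's inequality \cite{Si} says that $\mathsf P(|G_l|\le\omega\text{ for all }l)\ge\prod_l\mathsf P(|G_l|\le\omega)$ for centered jointly Gaussian $G_l$. Hence $\mathsf P(\mathcal E)\ge2^{-14mR}$. On $\mathcal E$, if $|u_j|\le s$ for $0\le j<L+R$, then Parseval's identity gives
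$$
\sum_{j<L}\Bigl(\sum_nw^i_nu_{n+j}\Bigr)^2\le9\omega^2s^2(L+R)=\frac{\eps s^2L}{16}.
$$
So the inner sum exceeds $s/4$ in modulus for at most $\eps L$ values of $j$.

Fix a representative $x'$ of each class, and put $y_i(j)=(g_i+\tilde\xi_i)(T^jx')$. A \emph{pattern} is a sequence $(I_j)_{j<L}$ of nonempty subsets of $\{1,\dots,m\}$, and its \emph{size} is $k=\sum_j(|I_j|-1)$. It \emph{occurs} for $x'$ if $|y_i(j)-y_{i'}(j)|\le4\tau$ whenever $i,i'\in I_j$.

To estimate the probability of this, let $J_i=\{j:i\in I_j,\ i\ne\min I_j\}$. Conditionally on $w^1,\dots,w^{i-1}$, the Gaussian vector $(y_i(j))_{j\in J_i}$ has to lie in a prescribed ball of radius $4\tau\sqrt L$. Its covariance is $\omega^2q_{x'}$ restricted to $\R^{J_i}$. Project it to a subspace of dimension $r\ge b|J_i|-\eps L$ given by nondegeneracy. The projection has density at most $(2\pi\omega^2\kappa)^{-r/2}$, and the projected ball has volume at most $(4\tau)^re^{\pi L}$. Since $\sum_i|J_i|=k$, the pattern occurs with probability at most
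$$
K^{mL}\tau^{bk-m\eps L},
$$
where $K\ge1$ depends only on $\omega$ and $\kappa$. Summing over representatives and patterns, the probability that some pattern with
$$
bk\ge\frac{\log N}{\log(1/\tau)}+(m+1)\eps L
$$
occurs is at most $(2K)^{mL}\tau^{\eps L}$. For $\tau<\tau_0$ this is less than $\mathsf P(\mathcal E)$. Fix an outcome in $\mathcal E$ for which no such pattern occurs.

Let $x$ be in the class of $x'$. Apart from at most $2m\eps L$ times $j<L$, no truncation takes place at $T^jx$, and $(g_i+\xi_i)(T^jx)$ is within $5\tau/4$ of $y_i(j)$ for all $i$. At the nonexceptional times let $I_j=\{i:T^jx\in\overline{V_i}\}$, and at the others let $I_j=\{1\}$. This pattern occurs for $x'$. The exceptional times add at most $2m^2\eps L$ to the sum of the orders, and the lemma follows.
\end{proof}

\section{Covers of small order; the construction}\label{sec3}

\subsection{Systems of metric mean dimension zero}

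The following proposition is the heart of the paper. It proves Theorem~\ref{main2} almost directly, and in Theorem~\ref{main} it handles the measures of entropy zero.

\begin{prop}\label{key}
If $\mdm(X,d)=0$, then the set of all non-rational ergodic measures is negligible.
\end{prop}

\begin{proof}
Apply Proposition~\ref{uniform} with Lipschitz functions $f_k$. The cost of $\Me(X)\setminus E$ is as small as we please, and each non-rational $\mu\in E$ has $\sigma_{f_k,\mu}(\Gamma_k)>0$ for some $k$. So we fix $k$ and $\delta\in(0,1)$, and write $f$, $\Gamma$, $\theta$, $\sigma_\mu$ for $f_k$, $\Gamma_k$, $\theta_k$, $\sigma_{f_k,\mu}$. It suffices to show that the closed set
$$
\K=\{\mu\in E:\sigma_\mu(\Gamma)\ge\delta\}
$$
is negligible.

For $\Lambda\ge1$, the total mass of the measure $\min\{\sigma_\mu,\Lambda\,\Leb\}$ equals
\begin{equation}\label{inf}
\inf_\chi\Bigl(\int(1-\chi)\,d\sigma_\mu+\Lambda\int\chi\,d\Leb\Bigr),
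\end{equation}
where $\chi$ ranges over the even trigonometric polynomials with $0\le\chi\le1$. Thus the mass is upper semicontinuous in $\mu$, and the set $\K_\Lambda$ of those $\mu\in\K$ for which it is at least $\delta/4$ is closed. We will prove two claims.
\begin{enumerate}
\item[1.] The set $\K_\Lambda$ is negligible.
\item[2.] If $\K'\subset\K\setminus\K_\Lambda$ is closed and $0<\eta<\frac12$, then $\cost(\K')\le C\eta+C/(\eta\Lambda)$.
\end{enumerate}
They suffice. Take $\Lambda=\eta^{-2}$ and an open set of capacity at most $\eta$ detecting all of $\K_\Lambda$. The members of $\K$ which it does not detect form a closed set $\K'$, and so $\cost(\K)\le C\eta$. By Lemma~\ref{transfer}, in both steps we may compute costs inside the relevant subsystems.

\smallskip
{\bf Step 1} (spread spectrum). Let $Y=Z_{\K_\Lambda}$ and $0<\eta<\frac12$. There are no periodic points in $Y$. So for an integer $P>1/\eta$ there is an open cover $\U=(U_1,\dots,U_m)$ of $Y$ with $U_i\cap T^pU_i=\emptyset$ for $0<p\le P$. Choose Lipschitz functions $g_i$ adapted to it, and put
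$$
v=f,\qquad b=\frac\delta{8\Lambda},\qquad\eps=\frac{b\eta}{8m^2}.
$$

Let $L$ be an integer, to be specified. By Lemma~\ref{band}, discarding the orbits which meet an open set of capacity at most $C\eta$ leaves a subsystem $Y'\subset Y$ in which the $L$ functions $f\cdot f\circ T^p$, $0\le p<L$, have gap $\eta/L$ for all ergodic measures. Let $\Omega$ be the union of the supports of these measures. We show that all points of $\Omega$ are $(b,\kappa,\eps)$-nondegenerate, for some $A$ and $\kappa$ independent of $L$.

Let $x\in\supp(\mu)\subset\Omega$, let $\varphi=\varphi_{\eta/L}$, and let $n_0=\lfloor R/2\rfloor$. By \eqref{exact},
\begin{equation}\label{gram}
\sum_n\varphi(n-n_0)\Bigl(\sum_{j<L}a_jf(T^{n+j}x)\Bigr)^2=\int\Bigl|\sum_{j<L}a_je(j\lambda)\Bigr|^2d\sigma_\mu .
\end{equation}
The terms with $0\le n<R$ add up to at most $\eta A\,q_x(a)$. The other terms make up a nonnegative form $q''$ of trace at most $CL/(\eta A)$. For large $A$, the form $q''$ has at most $\eps L$ eigenvalues above $\delta/16$.

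The right side of \eqref{gram} dominates the form $q'$ obtained by replacing $\sigma_\mu$ with $\min\{\sigma_\mu,\Lambda\,\Leb\}$. The eigenvalues of $q'$ are at most $\Lambda$, and its diagonal entries are at least $\delta/4$. Comparing traces, the restriction of $q'$ to any $\R^I$ has at least $b|I|$ eigenvalues not smaller than $\delta/8$. This gives nondegeneracy, with $\kappa=\delta/(16\eta A)$.

Since $\mdm(X,d)=0$ and our functions are Lipschitz, we can now choose $\tau<\tau_0$, and then $L$, so that $Y$ splits into $N$ classes as in Lemma~\ref{filter} with
$$
\log N\le\tfrac12b\eta L\log(1/\tau).
$$
The lemma gives a shrinking $\V$ with $\int\ord(\V,x)\,d\mu\le\eta$ for every $\mu\in\Me(Y')$. Hence the closed set $\{\ord(\V,\cdot)\ge1\}$ has, in $Y'$, a neighborhood of capacity at most $2\eta$.

On the subsystem of $Y'$ formed by the orbits which avoid this neighborhood, the sets $V_i$ form a clopen partition. There Krieger's marker construction applies:
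$$
F_1=V_1,\qquad F_{i+1}=F_i\cup\Bigl(V_{i+1}\setminus\bigcup_{|p|\le P}T^pF_i\Bigr).
$$
The clopen set $F_m$ meets every orbit of the subsystem and has capacity at most $1/P<\eta$. Altogether $\cost(\K_\Lambda)\le C\eta$, which proves the first claim.

\smallskip
{\bf Step 2} (concentrated spectrum). Let $Y=Z_{\K'}$. For each $\mu\in\K'$, some $\chi$ makes the expression in \eqref{inf} smaller than $\delta/4$, and the same $\chi$ works near $\mu$. The expression is affine in $\chi$. So a partition of unity yields such polynomials $\chi_\mu$, of bounded degree and depending continuously on $\mu\in\K'$. They satisfy
$$
\int\chi_\mu\,d\Leb\le\frac1{4\Lambda},\qquad\sigma_\mu(\{\chi_\mu<\tfrac12\})\le\frac\delta2 .
$$
Let $H_\mu=\vartheta\circ\chi_\mu$, where $\vartheta:[0,1]\to[0,1]$ is smooth, vanishes on $[0,\frac14]$ and equals $1$ on $[\frac12,1]$. The Fourier coefficients of $H_\mu$ are real and decay faster than any power, uniformly in $\mu$. Define a continuous function on $Y$ by
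$$
v(x)=\sum_n\hat H_{\mu_x}(n)\,f(T^nx).
$$
For $\mu\in\K'$ we have $\sigma_{v,\mu}=H_\mu^2\sigma_\mu$, and this measure gives mass at least $\delta/2$ to $\Gamma$. Therefore
$$
\int(v\circ T^p-v)^2\,d\mu\ge8\delta\theta^2p^{-4}\qquad(p\ge1).
$$

Let $L$ be large. As before, at a cost of at most $C\eta$ we pass to a subsystem $Y'\subset Y$ in which the functions $(v\circ T^p-v)^2$, $0<p<L$, have gap $\eta/L$ for all ergodic measures. Let $\Omega$ be the union of their supports. By \eqref{peak}, there is an integer $A\le C/\eta$ such that the pseudometric
$$
\rho(x,y)=\max_{0\le n<AL}|v(T^nx)-v(T^ny)|
$$
satisfies
\begin{equation}\label{sep}
\rho(T^ix,T^jx)\ge L^{-3}\qquad(x\in\Omega,\ 0<|i-j|<L).
\end{equation}

Next we count the blocks $(v(T^nx))_{0\le n<M}$, where $M=(A+1)L$. Replace the sequence $f(T^nx)$ by the $3M$-periodic one which agrees with it on $[-M,2M)$. This changes the block by at most $L^{-8}$, and turns it into
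$$
\sum_{l<3M}H_{\mu_x}\bigl(\tfrac l{3M}\bigr)\,c_l\,e\bigl(\tfrac{ln}{3M}\bigr),\qquad|c_l|\le1 .
$$
Once $3M$ exceeds the degrees of the polynomials $\chi_\mu$, the number of nonzero terms is at most
$$
4\sum_{l<3M}\chi_{\mu_x}\bigl(\tfrac l{3M}\bigr)=12M\int\chi_{\mu_x}\,d\Leb\le\frac{3M}\Lambda .
$$
Record which terms are nonzero, and round their coefficients to precision $L^{-9}$. This splits $\Omega$ into
$$
N\le2^{3M}L^{57M/\Lambda}
$$
classes, in each of which the blocks differ by at most $L^{-7}$.

Put $r=L^{-3}/10$, and choose an $r$-dense set $\Sigma$ in $(Y,\rho)$ with $|\Sigma|\le e^{L^2}$. Let $\xi_s$, $s\in\Sigma$, be independent exponential variables of mean $1$, and define
$$
g(x)=\max_{s\in\Sigma}\bigl(\xi_s-L^2\rho(x,s)/r\bigr).
$$
This function is $10L^5$-Lipschitz for $\rho$. Let $g'(x)$ be the same maximum, taken only over those $s$ with $\rho(x,s)\le4r$. With probability at least $\frac12$ all $\xi_s$ are below $3L^2$, and then $g=g'$.

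For $x\in\Omega$, the variables $g'(T^jx)$, $0\le j<L$, are independent by \eqref{sep}. Each has density at most $1$. Indeed, the density at $t$ of a maximum of independent shifted exponential variables is either zero or the probability that exactly one of them exceeds $t$. Let $k=\lceil58M/\Lambda\rceil+1$, and fix a representative of each class. The probability that, for some representative $x'$, some $k$ of the values $g'(T^jx')$, $0\le j<L$, are pairwise within $3/L$ is at most
$$
N\,2^L\,(6/L)^{k-1}.
$$
This tends to zero as $L\to\infty$. Fix an outcome in which it does not happen and $g=g'$.

The open set
$$
U=\{x\in Y':g(x)>g(T^px)-1/L\text{ for all }|p|<L\}
$$
meets every orbit in $Y'$, as it contains the points where $g$ is close to its supremum over the orbit. Let $x\in\Omega$. The values of $g$ at the visits of $x$ to $U$ during the times $0\le j<L$ are pairwise within $1/L$. Passing to the representative of $x$ changes each of them by at most $10L^{-2}\le1/L$. So there are fewer than $k$ such visits. Hence the capacity of $U$ in $Y'$ is at most $k/L\le C/(\eta\Lambda)$, and the second claim is proved.
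\end{proof}

\subsection{The general case}

We prove the upper bounds in Theorems~\ref{main} and~\ref{main2} together. Fix a metric $d$, a finite $\gamma>\mdm(X,d)$, and assume one of the following:
\begin{enumerate}
\item[(I)] $\dimr(X,T)<\gamma$;
\item[(II)] $\mdm(X,d)=0$, and every rational subsystem has dimension less than $\gamma$.
\end{enumerate}
Fix an open cover $\U=(U_1,\dots,U_m)$ and $\eps\in(0,1)$, and put $\gamma'=\gamma+9m^2\eps$. We will find a shrinking of $\U$ whose order has integral at most $\gamma'+\eps$ for every invariant measure. This gives $\dim(X,T)\le\gamma$.

Where an orbit visits a rarely visited set, we can cut it into blocks and treat each block separately. Elsewhere we will use Lemma~\ref{filter}. Because the rarely visited set can be chosen only at the end, we first work with all possible ways of cutting at once.

\smallskip
{\bf Step 1} (blocks). Let $g_i$ be Lipschitz functions adapted to $\U$. Choose $\tau<\frac12$ with $\tau^\eps<48^{-m}$, and an integer $Q$, so that $X$ splits into at most $\tau^{-\gamma Q}$ classes on which all $g_i\circ T^r$, $0\le r<Q$, vary by at most $\tau$. There are numbers $\xi_{i,r}\in[0,\frac14]$ such that, for every $x$,
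\begin{equation}\label{block}
\sum_{r<Q}\Bigl(\bigl|\{i:g_i(T^rx)+\xi_{i,r}\ge\max_j(g_j(T^rx)+\xi_{j,r})-\tau\}\bigr|-1\Bigr)\le(\gamma+\eps)Q .
\end{equation}
Indeed, choose them independently and uniformly. For a representative of a class, a given pattern of size $k$ occurs with tolerance $3\tau$ with probability at most $(24\tau)^k$. So \eqref{block} fails with probability at most $\tau^{-\gamma Q}48^{mQ}\tau^{(\gamma+\eps)Q}<1$.

Let $\Delta\subset\R^Q$ be the simplex spanned by $0$ and the basis vectors $\mathbf e_r$, $r\in\Z/Q\Z$. Let $\tilde X=X\times\Delta^\Z$, acted on by the product $\tilde T$ of $T$ and the shift. We think of $\mathbf e_r$ as ``position $r$ in a block'' and of $0$ as ``no block''. Let $\Irr$ be the open set of those $(x,s)$ for which $(s_0,s_1)$ is neither $(0,0)$ nor of the form $(\mathbf e_r,\mathbf e_{r+1})$. Formula \eqref{shrink}, with $\xi_i(x,s)=\sum_rs_{0,r}\xi_{i,r}$, defines a shrinking $\V_0$ of the cover $(U_i\times\Delta^\Z)_i$.

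Put $B=3mQ/\eps$. For an open cover $\V$ of $\tilde X$ with $m$ members, consider the upper semicontinuous function
$$
\Theta_\V=\ord(\V,\cdot)-B\,\mathbf 1_{\Irr}.
$$
If $\V$ is a shrinking of $\V_0$ and each of $s_0,\dots,s_{N-1}$ has coordinate sum $1$, then
\begin{equation}\label{tiled}
\sum_{n<N}\Theta_\V(\tilde T^n(x,s))\le(\gamma+\eps)N+2mQ .
\end{equation}
To check this, split the times at the visits to $\Irr$. Each remaining run consists of complete blocks, to which \eqref{block} applies, and fewer than $2Q$ other times. Each visit to $\Irr$ thus adds at most $m+2mQ\le B$.

\smallskip
{\bf Step 2} (tame sets). For $\mu\in\M(X)$ let $\Psi_\V(\mu)$ be the maximum of $\int\Theta_\V\,d\nu$ over the invariant measures $\nu$ on $\tilde X$ which project to $\mu$. This function is upper semicontinuous in $\mu$, and shrinking $\V$ does not increase it. Call $\K\subset\M(X)$ \emph{tame} if every open cover $\W$ of $\tilde X$ with $m$ members has a shrinking $\V$ with $\Psi_\V<\gamma'$ on $\K$.

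\smallskip
(a) \emph{If $\mathsf D(\K)<\gamma$, then $\K$ is tame.}

Given $\W$, choose a fine open cover $\mathcal A$ of $X$ with $\int\ord(\mathcal A,x)\,d\mu<\gamma$ for $\mu\in\K$, and a large integer $a$. For each $|n|\le a$ choose a finite cover of $[0,1]$ by short relatively open intervals, and let $G_n$ be the set of points lying in the closures of at least two of them. We can arrange that the sets $G_n$ are pairwise disjoint and miss $0$ and $1$.

Cover $\tilde X$ by products, using $\mathcal A$ for $x$ and the $n$th cover for each coordinate of $s_n$. If the covers are fine enough and $a$ is large enough, the closure of each product lies in a member of $\W$. Grouping the products accordingly gives a shrinking $\V$ of $\W$. Its order at $(x,s)$ is at most $\ord(\mathcal A,x)$, unless $s_{n,r}\in G_n$ for some $n$ and $r$. For an invariant $\nu$, the latter event has measure at most
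$$
\sum_r\sum_{|n|\le a}\nu(s_{0,r}\in G_n)\le Q\,\nu(\Irr).
$$
Since $mQ\le B$, we get $\Psi_\V\le\gamma$ on $\K$.

\smallskip
(b) \emph{The ergodic measures of positive entropy are covered by countably many tame sets.}

Let $p\in(0,1)$ be rational, put $\varsigma^2=p(1-p)$, and let $A$ be a positive integer. Let $v$ be the truncation to $[-p,1-p]$ of a member of a fixed countable dense subset of $C(X,\R)$. Let $\K(p,A,v)$ consist of the invariant measures $\mu$ such that, for every $L$, the following two conditions hold on a set of measure at least $1-\eps$:
\begin{itemize}
\item $x$ is $(1,\varsigma^2/16,\eps)$-nondegenerate;
\item $v(T^jx)\notin\{-p,1-p\}$ for at most $\eps L$ indices $0\le j<L+R$.
\end{itemize}

Let $\mu$ be ergodic with positive entropy. By Sinai's factor theorem, it has every Bernoulli shift of sufficiently small entropy as a factor. So for some $p$ there is a function $v_0$ with values $-p$ and $1-p$, of mean zero, whose iterates are independent. By Lusin's theorem, $v$ can be chosen so that $\beta=\mu(v\ne v_0)$ is as small as we like.

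Let $G(x)$ be the $R\times L$ matrix with entries $R^{-1/2}v(T^{n+j}x)$, so that $q_x(a)=|G(x)a|^2$. Define $G_0(x)$ in the same way from $v_0$. Each entry of $G_0^{\mathsf t}G_0$ is an average of $R$ uncorrelated variables. In the Hilbert--Schmidt norm we thus have
$$
\int\|G_0^{\mathsf t}G_0-\varsigma^2\mathrm{Id}\|^2d\mu\le\frac LA,\qquad\int\|G-G_0\|^2d\mu\le\beta L .
$$
Choose $A$ large and then $\beta$ small. By Markov's inequality, for every $L$, each of the following three numbers is at most $\eps L/2$, simultaneously with probability at least $1-\eps$:
\begin{itemize}
\item the number of eigenvalues of $G_0^{\mathsf t}G_0$ below $\varsigma^2/2$;
\item the number of singular values of $G-G_0$ above $\varsigma/4$;
\item the number of indices $j<L+R$ with $v(T^jx)\ne v_0(T^jx)$.
\end{itemize}
Then $|Ga|\ge\varsigma|a|/4$ on a subspace of codimension at most $\eps L$. Hence $\mu\in\K(p,A,v)$.

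It remains to show that $\K(p,A,v)$ is tame. Given $\W$, choose adapted functions which depend only on $x$ and $s_{-a},\dots,s_a$, for some $a$, and are Lipschitz in these variables. Let $\Omega$ be the set of points $(x,s)$ such that $x$ satisfies the two defining conditions of $\K(p,A,v)$, and $(x,s)$ visits $\Irr$ at most $\eps L/Q$ times during its first $L$ iterates. For suitable arbitrarily small $\tau$ and all large $L$, the records on $\Omega$ are determined up to $\tau$ by three pieces of data:
\begin{itemize}
\item the class of the orbit segment of $x$ of length $L$, with at most $\tau^{-\gamma L}$ possibilities;
\item the rounded values of $v$, with at most $3^{L+R}(2/\tau)^{\eps L}$ possibilities;
\item the rounded values of $s_{-a},\dots,s_{L+a-1}$, with at most $(Q+2)^L(K/\tau)^{\eps L+2aQ}$ possibilities, where $K$ depends only on the adapted functions.
\end{itemize}
The last bound holds because all but $\eps L/Q+2a$ of these $s_j$ are vertices of $\Delta$. So we can choose $\tau<\tau_0$ and $L$ for which the number of classes is at most $\tau^{-(\gamma+3\eps)L}$.

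Lemma~\ref{filter} gives a shrinking $\V$ such that $\sum_{j<L}\Theta_\V\circ\tilde T^j$ is at most $(\gamma+3\eps+4m^2\eps)L$ on $\Omega$. At points with more than $\eps L/Q$ visits to $\Irr$, this sum is negative. At all other points it is at most $mL$. These other points have measure at most $\eps$ for any invariant measure projecting into $\K(p,A,v)$. Therefore $\Psi_\V\le\gamma+8m^2\eps<\gamma'$ on $\K(p,A,v)$.

\smallskip
{\bf Step 3} (the rarely visited set). Put $\eta=\eps/(10B)$. We claim that there are an open set $U\subset X$ and a shrinking $\V$ of $\V_0$ such that
\begin{equation}\label{goal}
\ocap(U)\le\eta\qquad\text{and}\qquad\Psi_\V(\mu)<\gamma'\ \text{ for all }\mu\in\Me(X_U).
\end{equation}

Under (II), Proposition~\ref{key} gives a set $U$ of capacity at most $\eta$ for which $X_U$ is rational. By (a), the set $\M(X_U)$ is tame, and \eqref{goal} follows.

Under (I), by (a) and (b) there are tame sets $\K_1,\K_2,\dots$ which cover all rational measures and all ergodic measures of positive entropy. Choose successively a shrinking $\V_j$ of $\V_{j-1}$ with $\Psi_{\V_j}<\gamma'$ on $\K_j$. The sets $O_j=\{\Psi_{\V_j}<\gamma'\}$ are open and increase with $j$.

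Take $Z$ and $E$ from Proposition~\ref{uniform}, and an open set $U'$ of capacity at most $\eta/2$ detecting all ergodic measures outside $E$. The set $\K=E\setminus\bigcup_jO_j$ is compact, and its members are non-rational and have entropy zero. By the variational principle, $Z_\K$ has topological entropy zero. By Proposition~\ref{key} and Lemma~\ref{transfer}, some open set $U''$ of capacity at most $\eta/2$ detects all of $\K$. The members of $E$ not detected by $U''$ form a compact subset of $\bigcup_jO_j$, so they lie in a single $O_J$. Now \eqref{goal} holds with $U=U'\cup U''$ and $\V=\V_J$.

\smallskip
{\bf Step 4} (cutting the orbits). By \eqref{goal} and (D), there is $N\ge2mQ/\eps$ such that
\begin{equation}\label{near}
\sum_{n<N}\Theta_\V\circ\tilde T^n<\gamma'N
\end{equation}
on $X_U\times\Delta^\Z$. By upper semicontinuity and compactness, \eqref{near} holds on $O\times\Delta^\Z$ for some open $O\supset X_U$.

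Let $g\ge0$ be continuous with $\{g>0\}=U$. By compactness there are $n_0$ and $g_0>0$ such that each $x\notin O$ has $g(T^tx)\ge g_0$ for some $|t|\le n_0$. Choose $M$ with $Mg_0\ge(n_0+N)^2+2$.

For a point $x$ and a time $j$, we give scores to the \emph{candidates} $t\in\Z\cup\{*\}$:
$$
\alpha_t(j)=Mg(T^tx)-(t-j)^2\quad(t\in\Z),\qquad\alpha_*(j)=1 .
$$
Let $\psi_t(j)$ be the weights proportional to $(\alpha_t(j)-\max_{t'}\alpha_{t'}(j)+1)_+$, normalized to have sum $1$. Put
$$
s_j(x)=\sum_{t\in\Z}\psi_t(j)\,\mathbf e_{j-t}\in\Delta .
$$
The map $\iota(x)=(x,s(x))$ is continuous and equivariant. We claim that
\begin{equation}\label{irr}
\mu(\iota^{-1}(\Irr))\le10\,\mu(U)\qquad(\mu\in\M(X)).
\end{equation}

An integer $t$ can receive positive weight only if $T^tx\in U$. The times at which it does form an interval $I_t$, at bounded distance from $t$, because the differences $\alpha_t-\alpha_{t'}$ are affine in $j$ for $t'\in\Z$. Call a time \emph{ambiguous} if two candidates have positive weight at it.

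Suppose that integers $t<t'$ both have positive weight at time $j$. Then $|\alpha_t(j)-\alpha_{t'}(j)|<1$, and this difference drops by at least $2$ at the next time. So $j$ is the last element of $I_t$. If $t$ and $*$ both have positive weight, then $0<\alpha_t(j)<2$, which holds for at most three values of $j$. Thus each visit to $U$ accounts for at most four ambiguous times.

If $\iota(T^jx)\in\Irr$, then $j$ or $j+1$ is ambiguous, or else the sole candidate changes between $j$ and $j+1$. In the latter case some $I_t$ ends at $j$ or begins at $j+1$. So each visit to $U$ accounts for at most ten visits to $\Irr$, at bounded distance from it. The ergodic theorem gives \eqref{irr}.

If $x\in O$, then \eqref{near} holds at $\iota(x)$. If $x\notin O$, then at each time $0\le j<N$ some score is at least $2$, so $*$ has weight zero. Then \eqref{tiled} applies, and \eqref{near} again holds at $\iota(x)$. Integrating \eqref{near} and using \eqref{irr}, we obtain
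$$
\int\ord(\iota^{-1}\V,x)\,d\mu\le\gamma'+10B\eta=\gamma'+\eps\qquad(\mu\in\M(X)).
$$
Since $\iota^{-1}\V$ is a shrinking of $\U$, both upper bounds are proved.

\smallskip
{\bf The lower bounds.} Clearly, $\dim(X,T)$ is not smaller than $\dimr(X,T)$ or than the dimension of any subsystem. This completes the proof of Theorem~\ref{main2}. For Theorem~\ref{main} we still need a metric with $\mdm(X,d)\le D$, where $D=\dim(X,T)$ may be assumed finite. This is the routine direction, and we follow the category argument of Lindenstrauss \cite{L} (compare \cite{GPW}).

Let $\mathcal G_k$ be the set of $F\in C(X,\ell^2)$ such that, for some $\tau<1/k$ and some $L$, the space $X$ is covered by fewer than $\tau^{-(D+2/k)L}$ sets of diameter less than $\tau$ in the pseudometric
$$
\max_{j<L}|F(T^jx)-F(T^jy)| .
$$
This set is open. To see that it is dense, take any $F$, a fine cover $\V$ with $\int\ord(\V,x)\,d\mu<D+1/k$ for all invariant $\mu$, and a subordinate partition of unity $(\phi_i)$. Then $F$ is close to $F'=\sum_i\phi_iF(x_i)$, where $x_i\in V_i$. By (D), for large $L$ the blocks $(F'(T^jx))_{j<L}$ lie in finitely many polytopes of dimension at most $(D+1/k)L$. Taking $\tau$ small shows that $F'\in\mathcal G_k$.

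Embeddings are residual in $C(X,\ell^2)$, so one of them belongs to every $\mathcal G_k$. By subadditivity in $L$, the metric it induces has $\mdm(X,d)\le D$. The proof of Theorem~\ref{main} is complete.\qed

\medskip
We close with two remarks. First, in a system of finite entropy without rational measures, Proposition~\ref{key} provides open sets of arbitrarily small capacity which meet every orbit. By \cite[Lemma 3.4]{OT}, such a system has the marker property. Example~\ref{exW} shows that the entropy assumption cannot be dropped here, and Example~\ref{exDL} shows the same for the assumption on measures.

Second, we do not settle the question, stated in \cite{DJLQ}, whether every aperiodic system has a zero-dimensional model with the same simplex of measures when the model is not required to be an extension. In finite entropy, Theorem~\ref{main2} gives a positive answer unless some subsystem carrying only odometers fails to have the small boundary property.

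\end{document}
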